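# Tensors of Superlinear Rank over Finite Fields with an NP Oracle

Claude

*Autonomous unpublished manuscript*

## Abstract

A random $N\times N\times N$ tensor has rank of order $N^2$, but all known lower bounds for explicit tensors are linear in $N$. Superlinear bounds have been derived from fine-grained hypotheses. For example, Chukhin, Kulikov, Mihajlin, and Smirnova (STACS 2026) showed that co-nondeterministic hardness of MAX-3-SAT yields a small family containing either a rigid matrix or a tensor of rank $N^{1+\Delta}$. That hypothesis has since been refuted.

We show that no hypothesis is needed if the construction may query an NP oracle. For an absolute constant $\Delta>0$ and every finite field, we prove the following.

- A deterministic polynomial-time algorithm with an NP oracle outputs $N\times N\times N$ tensors whose rank is at least $N^{1+\Delta}$ for infinitely many $N$.
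- The corresponding cubic forms require arithmetic circuits of size $\Omega(N^{1+\Delta})$ for these $N$.

The proof contradicts the nondeterministic time hierarchy. Its main tool is a zero test for low-rank tensors modulo a huge prime power, whose leading cost does not depend on the modulus.

## 1 Lower Bounds for Tensor Rank

The rank of a three-dimensional tensor is the least number of rank-one tensors that sum to it. Up to a factor of two, this is the number of multiplications needed to compute the associated bilinear map [Str73]. Over a finite field, counting shows that almost all $N\times N\times N$ tensors have rank $\Omega(N^2)$. Constructing a family of superlinear rank has been a central problem of algebraic complexity since Strassen's work.

### Conditional Constructions

Tensors of low rank give fast algorithms, so hardness assumptions give tensors of high rank. Nederlof [Ned20] obtained a result of this kind from the hardness of bipartite TSP. Björklund and Kaski [BK24] and Pratt [Pra24] used the Set Cover conjecture.

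Our starting point is the work of Chukhin, Kulikov, Mihajlin, and Smirnova [CKMS26]. They assume that MAX-3-SAT has no co-nondeterministic algorithm running in time $2^{(1-\varepsilon)n}$. From this they build two generators with polylogarithmic seed, one of which outputs a very rigid matrix or a tensor of rank $N^{1+\Delta}$. An NP oracle finds a good seed in quasipolynomial time. They ask whether the matrix alternative can be removed.

Their assumption is now known to be false: the refutations of the hyperclique hypothesis [ALPPW26, CIMY26, Fis26] solve MAX-3-SAT in time $2^{(1-\varepsilon)n}$.

### Lower Bounds from Algorithms

The method of Williams [Wil13] rests on the nondeterministic time hierarchy, which is a theorem. Alman and Chen [AC19] used it to construct rigid matrices with an NP oracle, and Bhangale, Harsha, Paradise, and Tal [BHPT24] reached rank $2^{\Omega(\log N/\log\log N)}$. Both works rely on a fast algorithm for counting the nonzero entries of a low-rank matrix. For tensors of rank above $N$ over a finite field, we know of no comparable deterministic algorithm, even for deciding whether all entries vanish.

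### 1.1 Our Contribution

We obtain tensors of superlinear rank without any assumption and without the matrix alternative.

**Theorem 1.** *There is a constant $\Delta>0$ with the following property. For every finite field $\mathbb F$, there is a deterministic polynomial-time algorithm with an NP oracle that, given $1^N$, outputs a tensor $\mathcal A_N\in\mathbb F^{N\times N\times N}$ such that $\operatorname{rank}(\mathcal A_N)\ge N^{1+\Delta}$ for infinitely many $N$.*

This gives a polynomially superlinear circuit lower bound in degree three, the smallest degree in which a single polynomial can need superlinearly many multiplications.

**Corollary 1.** *For infinitely many $N$, every arithmetic circuit over $\mathbb F$ computing $\sum_{i,j,l}\mathcal A_N[i,j,l]\,x_iy_jz_l$ has at least $N^{1+\Delta}/6$ multiplication gates.*

The oracle can be replaced by nondeterminism and a short advice string.

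**Corollary 2.** *There is a nondeterministic polynomial-time machine with the following property. For infinitely many $N$, on input $1^N$ and a suitable advice string of $O(\log N)$ bits, it has an accepting path, and every accepting path outputs a tensor in $\mathbb F^{N\times N\times N}$ of rank at least $N^{1+\Delta}$.*

### 1.2 Known Constructions

#### Explicit Tensors

Alexeev, Forbes, and Tsimerman [AFT11] constructed tensors of rank $3N-O(\log N)$ in polynomial time. Coding bounds give a somewhat larger constant over $\mathbb F_2$ [BD80]. Arguments that pass linearly to matrix rank cannot exceed $8N$ [EGOW18]; see [Lov26] for recent work on going beyond linear flattenings.

Superpolynomial lower bounds for general arithmetic circuits were announced in November 2026 (see the account in [NC26]). We are not aware of any consequence of them for three-dimensional tensors.

#### Semi-Explicit Tensors

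Tensors of nearly maximal rank can be written down over number fields of exponential degree; see Narayanan [Nar26]. Over finite fields, finding such tensors is an instance of range avoidance [Kor21]. That problem can be solved with an NP oracle and zero-error randomness [CHR24, Li24]. It can also be solved, infinitely often, with promise-MA queries and one bit of advice [RW26]. To our knowledge, no deterministic polynomial-time construction with an NP oracle was known to achieve superlinear rank.

### 1.3 Discussion and Open Problems

The constant $\Delta$ is very small, and we do not optimize it. The bound holds for infinitely many $N$ rather than for all large $N$. Also, [CKMS26] asked for a small family generated without an oracle, and Theorem 1 does not provide one.

**Open Problem 1.** *Generate, without an oracle, a quasipolynomial number of tensors one of which has superlinear rank.*

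Our verifier must write down the coefficients of a decomposition, which is why we work over finite fields.

**Open Problem 2.** *Prove Theorem 1 over $\mathbb C$.*

### Structure of the Paper

Section 2 outlines the argument, and Section 3 collects the tools. Section 4 develops the zero test. Section 5 applies it to short sequences of local linear maps. Section 6 proves the results stated above.

## 2 Proof Ideas

Suppose that every $k\times k\times k$ tensor we can construct has rank at most $k^{1+\delta}$ over $\mathbb F_p$. We then verify a nondeterministic computation with about $2^n$ constraints in time $2^{(1-\Omega(1))n}$, which is impossible. As in [CKMS26], the verifier guesses low-rank decompositions and computes with them directly. The assumption also gives nearly quadratic matrix multiplication.

### 2.1 Zero Tests

Over the integers, a sum of rank-one tensors is zero exactly when its squared norm is zero, and three Gram matrices determine this norm. Sum-of-squares tests of this kind were used for lower bounds by Williams [Wil18]. They are not sound modulo $p$.

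Using the assumption repeatedly gives decompositions modulo $M=p^e$, even for exponentially large $e$. Our main observation is that when a suitably normalized decomposition sums to a multiple of $M$, the quotient has entries of only $O(n)$ bits. The verifier guesses the whole quotient and then tests an identity over the integers.

This takes time about $k^3$, so by itself it saves nothing. However, the leading term does not grow with $e$. We can therefore pack exponentially many computations into one computation with long integers, by the Chinese remainder theorem, and check them all for the price of one.

### 2.2 Products

The constraints involve entrywise products, and these square the rank. We avoid forming them. By a construction of Ruzsa and Szemerédi [RS78], an entrywise product embeds into a matrix product of almost the same size; Strassen [Str87] proved the analogous fact for degenerations.

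If the left matrix has low rank as a three-dimensional tensor, multiplication by it factors into a constant number of linear maps. Each map touches at most a third of the index bits, and the intermediate tables hardly grow. We call such a sequence a *program*.

### 2.3 Packing Twice

The first use of packing computes inner products of program outputs in time $2^{(1-\beta)n}$. We cut a few wires, as in classical simulations of quantum circuits [PHOW20], and pack the resulting smaller programs together.

The second use packs $2^{\gamma n}$ Boolean constraints into one congruence between long integers, in the manner of Gödel's coding of sequences. The norm test checks these congruences, using the inner products from the first step.

## 3 Preliminaries

Fix a prime $p$. A *digit* is an integer in $\{0,\dots,p-1\}$. The parameter $n$ is a sufficiently large multiple of $3$. We choose small positive rational constants $\beta\ge\gamma\ge\delta$, in this order. Constants hidden by $O(\cdot)$ in exponents are absolute: they do not depend on $p,\beta,\gamma,\delta$. Factors $2^{o(n)}$ are absorbed into $2^{O(\delta n)}$.

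### 3.1 Tables and Tensor Rank

A *table* on $\ell$ bits is a function $\{0,1\}^\ell\to\mathbb Z$. We write $\langle\cdot,\cdot\rangle$ for the inner product, $\|\cdot\|$ for the Euclidean norm, and $\circ$ for the entrywise product. Congruences between tables are entrywise.

A *split* is a partition of the $\ell$ bits into three *legs* of $\ell/3$ bits each. It turns a table into a $k\times k\times k$ tensor with $k=2^{\ell/3}$. A *brick* is a sum of at most $k$ rank-one tables $u\otimes v\otimes w$ whose vectors have digit entries. It is always given by the list of these vectors.

### 3.2 Nondeterministic Time

We describe algorithms for random access machines. With nondeterminism, Turing machines simulate them with polylogarithmic overhead [GS89].

**Theorem 2** ([Žák83]). *For rationals $0<a<b$, there is a unary language in $\mathsf{NTIME}[2^{b\nu}]\setminus\mathsf{NTIME}[2^{a\nu}]$, where $\nu$ is the input length.*

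A map $\{0,1\}^r\to\{0,1\}^r$ is a *projection* if each output bit is a constant, an input bit, or a negated input bit. The following is a consequence of the PCP of Ben-Sasson and Viola.

**Theorem 3** ([BV14]). *Let $L\in\mathsf{NTIME}[T]$. Given $x$, one can compute in time $\operatorname{poly}(|x|,\log T)$ a number $r$ with $2^r\le T\operatorname{polylog}T$, projections $\varphi_1,\dots,\varphi_d$ on $\{0,1\}^r$, and a 3-CNF $\Psi$ in $d$ variables, with the following property. We have $x\in L$ if and only if some $\pi\colon\{0,1\}^r\to\{0,1\}$ satisfies*
$$\Psi\big(\pi(\varphi_1(z)),\dots,\pi(\varphi_d(z))\big)=1\quad\text{for all }z\in\{0,1\}^r. \tag{1}$$

### 3.3 Entrywise Products as Matrix Products

**Lemma 1** (after [RS78]). *For every $s$, there are $s'=s/2+o(s)$, divisible by $3$, and maps $\rho,\sigma,\tau\colon\{0,1\}^s\to\{0,1\}^{s'}$ such that*
$$\rho(x)=\rho(z),\quad\sigma(x)=\sigma(y),\quad\tau(y)=\tau(z)\qquad\Longrightarrow\qquad x=y=z .$$
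*The maps act separately on four blocks of the input, sending $s/4+O(1)$ bits to $s/8+o(s)$ bits. The block maps can be tabulated in time $2^{s/4+o(s)}$.*

*Proof.* The property is preserved under concatenation of blocks, so consider one block of $s_0$ bits. Behrend's construction [Beh46] gives, in time $g^{1+o(1)}$, a set $\Lambda\subseteq[g]$ of size $g^{1-o(1)}$ with no nontrivial three-term progression. Choose $g=2^{s_0/2+o(s_0)}$ with $g|\Lambda|\ge2^{s_0}$. Identify the block values with distinct pairs $(a,\lambda)\in[g]\times\Lambda$, and put
$$\rho=a,\qquad\sigma=a+\lambda,\qquad\tau=a+2\lambda .$$
The three equalities give $\lambda_x+\lambda_y=2\lambda_z$. Hence $\lambda_x=\lambda_y=\lambda_z$, and then $a_x=a_y=a_z$. Padding with zero bits makes $s'$ divisible by $3$. ∎

Taking two of $x,y,z$ equal shows that $(\rho,\sigma)$, $(\sigma,\tau)$, and $(\rho,\tau)$ are injective. For a table $W$ on $s$ bits, let $E_1W$ be the $2^{s'}\times2^{s'}$ matrix with entry $W(x)$ at position $(\rho(x),\sigma(x))$ and zeros elsewhere. Define $E_2$ and $E_3$ in the same way from $(\sigma,\tau)$ and $(\rho,\tau)$. The transposed operator $E_i^{\mathsf T}$ reads off the entries at these positions. Lemma 1 gives
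$$W\circ S=E_3^{\mathsf T}\big(E_1W\cdot E_2S\big), \tag{2}$$
where the dot is the matrix product.

### 3.4 Protocols

A *protocol* consists of a nondeterministic *verifier* and a *prover* that supplies its guesses. The prover is a deterministic algorithm running in time $2^{O(n)}$, except that it may make *requests*.

In a request, the prover writes down a tensor in $\mathbb F_p^{k\times k\times k}$, for some $k\ge2^{\delta n}$. It receives an arbitrary decomposition into at most $k^{1+\delta}$ rank-one tensors. If there is no such decomposition, the prover is *stuck* at this tensor.

Every protocol below has two properties.

- *Soundness.* Whatever is guessed, if the verifier does not reject, then its conclusion or computed value is correct.
- *Completeness.* If the claim under test is true and the guesses come from a prover that does not get stuck, then the verifier does not reject.

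The *time* of a protocol is the running time of its verifier. The verifier rejects any guess that exceeds the prescribed size.

## 4 Zero Tests Modulo a Large Integer

We first lift decompositions from $p$ to powers of $p$.

**Lemma 2.** *Let $W$ be a table with a split, where $k=2^{\ell/3}\ge2^{\delta n}$. With $e$ requests, the prover obtains at most $e\lceil k^\delta\rceil$ bricks $C_i$ and coefficients $c_i\in\{1,p,\dots,p^{e-1}\}$ such that $W\equiv\sum_ic_iC_i\pmod{p^e}$.*

*Proof.* Start with $W_0=0$. Given $W_j\equiv W\pmod{p^j}$, request a decomposition of $(W-W_j)/p^j$ modulo $p$. Read its vectors as digit vectors and group its terms into $\lceil k^\delta\rceil$ bricks. Adding these to $W_j$ with coefficient $p^j$ gives $W_{j+1}$. ∎

The next protocol is run once, before all the others.

**Lemma 3.** *After a protocol of time $2^{O(\delta n)}$, the verifier can multiply an $x\times y$ matrix by a $y\times z$ matrix, both with $b$-bit integer entries, in time*
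$$\frac{xyz}{\mu}\,b^{O(1)}\,2^{O(\delta n)},$$
*provided that $\mu=\min(x,y,z)\le2^n$.*

*Proof.* Let $g=2^{\lceil\delta n\rceil}$ and $e=2n$. Apply Lemma 2 to the tensor of $g\times g$ matrix multiplication, which has side $g^2$. This gives a bilinear algorithm over $\mathbb Z/p^e$ with at most $2eg^{2+2\delta}$ products. The verifier guesses it and checks it directly in time $2^{O(\delta n)}$.

Apply this algorithm recursively to $\mu\times\mu$ matrices. The depth $h$ satisfies $g^h\le g\mu$ and $h\le1/\delta+1$. The number of ring operations is at most
$$h\,g^{O(1)}\,(2eg^{2+2\delta})^h\le\mu^22^{O(\delta n)}.$$
For $0/1$ matrices the result is exact, because $\mu<p^e$. For the general case, split the entries into signs and bits, and split the matrices into $\mu\times\mu$ blocks. ∎

The point of the following lemma is that $M$ does not appear in the term $2^{\ell+O(\delta n)}$.

**Lemma 4.** *Fix a split of $\ell$ bits, where $n/2\le\ell\le n$. Let*
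$$Y=\sum_{i=1}^Rc_iT_i,$$
*where $0\le c_i<M$, all entries of the tables $T_i$ lie in $[0,V]$, and $R,V\le2^{O(n)}$. There is a protocol that computes $\|Y-MQ\|^2$ for some integer table $Q$. When the guesses come from the prover, $Q=\lfloor Y/M\rfloor$.*

*The verifier needs the inner products $\langle T_i,T_{i'}\rangle$, and the inner products $\langle T_i,C\rangle$ for $2^{O(\delta n)}$ bricks $C$. Apart from computing these, it takes time*
$$2^{\ell+O(\delta n)}+R^2(\log M)^{O(1)}2^{O(\delta n)}.$$

*Proof.* The entries of $\lfloor Y/M\rfloor$ lie in $[0,RV]$. The verifier guesses all entries of a table $Q$ in this range and computes $\|Q\|^2$.

Choose $f=O(n)$ with $p^f>2^\ell RV^2$. Following Lemma 2, the verifier guesses $2^{O(\delta n)}$ bricks $C_j$ and coefficients $c'_j$, and checks that
$$Q\equiv\sum_jc'_jC_j\pmod{p^f}.$$
Writing out all entries of a brick is a product of a $k^2\times k$ matrix and a $k\times k$ matrix, where $k=2^{\ell/3}$. By Lemma 3, the whole check takes time $2^{\ell+O(\delta n)}$.

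Since $0\le\langle T_i,Q\rangle<p^f$, this inner product is the least nonnegative residue of $\sum_jc'_j\langle T_i,C_j\rangle$ modulo $p^f$. The verifier therefore knows every term of
$$\|Y-MQ\|^2=\sum_{i,i'}c_ic_{i'}\langle T_i,T_{i'}\rangle-2M\sum_ic_i\langle T_i,Q\rangle+M^2\|Q\|^2 .\qquad∎$$

In the *norm test with bound $\theta$*, the verifier runs this protocol and rejects if the value exceeds $\theta$. If it does not reject, $Y$ is congruent modulo $M$ to a table of squared norm at most $\theta$. The prover passes whenever the table of least nonnegative residues of $Y$ has squared norm at most $\theta$. The case $\theta=0$ is the *zero test* for the claim $Y\equiv0\pmod M$.

**Lemma 5.** *Fix a split of $\ell$ bits, where $n/2\le\ell\le n$, and let $k=2^{\ell/3}$. Let $Y$ be given as a sum of at most $kD$ rank-one tables whose vectors have entries in $[0,M)$, where $\max(2,\log_2M)\le D\le2^n$. The claim $Y\equiv0\pmod M$ has a protocol of time*
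$$2^{\ell+O(\delta n)}+k^2D^{O(1)}2^{O(\delta n)}.$$

*Proof.* Expand all three vectors of every term in binary, and reduce the resulting powers of two modulo $M$. This replaces $Y$ by a congruent combination of $kD^{O(1)}$ rank-one $0/1$ tables, with coefficients in $[0,M)$. Apply the zero test with $V=1$.

These tables and the terms of the bricks in Lemma 4 form a list of $kD^{O(1)}2^{O(\delta n)}$ rank-one tables. Since
$$\langle u\otimes v\otimes w,\,u'\otimes v'\otimes w'\rangle=\langle u,u'\rangle\langle v,v'\rangle\langle w,w'\rangle,$$
all the required inner products come from three Gram matrices. Lemma 3 computes them within the stated time. ∎

## 5 Programs

A *register* is a set of named bits. A *gate* that reads the bits $I$ and writes the bits $O$ is a $2^{|O|}\times2^{|I|}$ matrix $G$. It turns a table $S$ on a register $I\sqcup J$ into the table
$$S'(o,j)=\sum_iG(o,i)\,S(i,j)$$
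on $O\sqcup J$. A *program* is a sequence of gates applied to the table $1$ on the empty register. It is *narrow* if:

- all gate entries are digits;
- every register has at most $n$ bits;
- every gate reads at most $n/3$ bits and writes at most $n/3$ bits.

The output of a narrow program with $K$ gates has entries in $[0,(p2^n)^K]$.

### 5.1 Inner Products in Less Than $2^n$ Time

**Lemma 6.** *There is an absolute constant $\beta>0$ such that the following holds for all $\delta\le\beta$. Given two narrow programs with at most $50$ gates each, whose outputs $T,T'$ are on the same register, a protocol computes $\langle T,T'\rangle$ in time $2^{(1-\beta)n+O(\delta n)}$.*

*Proof.* Append the transposed gates of the second program, in reverse order, to the first. The result has at most $100$ gates and outputs the number $\langle T,T'\rangle$.

Store its bits in $n$ slots, with unused slots holding $0$. After padding with zeros, each gate is a square digit matrix acting on at most $n/3$ slots, and as the identity on the others. The desired number is the $(0,0)$ entry of the product of these gates. Put
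$$\ell=3\lfloor(1-\beta)n/3\rfloor,\qquad k=2^{\ell/3}.$$

*Cutting.* If a gate acts on more than $\ell/3$ slots, choose $s\le\beta n$ of them so that $\ell/3$ remain. The gate is a sum of $4^s$ products of two gates: a matrix unit on the chosen slots, and a submatrix on the remaining ones. Expanding these sums gives at most $2^{200\beta n}$ products of at most $200$ gates, each gate acting on at most $\ell/3$ slots.

Next, fix a set $J$ of $n-\ell\le2\beta n$ slots, and sum over the contents of $J$ between consecutive gates. Once these contents are fixed, a gate becomes one of its submatrices, or zero, acting on its slots outside $J$.

Thus $\langle T,T'\rangle$ is a sum of at most $2^{600\beta n}$ numbers $a_j$. Each $a_j$ is the $(0,0)$ entry of a product of at most $200$ digit gates on $\ell$ slots. The $i$-th gate acts on the same slots for every $j$.

*Packing.* Let $q_j$ be the least power of the $j$-th prime that exceeds $(p2^n)^{200}$, so that $0\le a_j<q_j$. Let $P=\prod_jq_j$.

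By the Chinese remainder theorem, there is a gate $G_i$ with entries in $[0,P)$ that agrees modulo each $q_j$ with the $i$-th gate of the $j$-th product. The verifier computes these gates in time $k^22^{O(\beta n)}$. Let $a$ be the $(0,0)$ entry of their product. Then $a\equiv a_j\pmod{q_j}$, so $a$ determines every $a_j$.

Let $M=p^e$ be the least power of $p$ above $(2^nP)^{200}$. Then $e=2^{O(\beta n)}$ and $0\le a<M$. It remains to find $a$ modulo $M$.

*Following the computation.* Start with the indicator table of the all-zero string and apply $G_1,G_2,\dots$ in turn. The verifier maintains a split and a list of at most $e\lceil k^\delta\rceil k$ rank-one tables whose sum is congruent modulo $M$ to the current table. Initially one term suffices. There are two moves.

1. *Applying a gate whose slots lie in one leg.* Extend the gate to a $k\times k$ matrix on that leg, and multiply the corresponding vector of every term by it, modulo $M$. By Lemma 3, this takes time $k^22^{O(\beta n)}$.

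2. *Exchanging $s\le\beta n$ slots of one leg with $s$ slots of another.* Each term becomes a sum of $4^s$ terms that have rank one in the new split, one for each value of the exchanged slots. The verifier guesses a list of the permitted length for the new split, which the prover obtains from Lemma 2. It checks by Lemma 5, with $D=2^{O(\beta n)}$, that the two lists have congruent sums.

A gate acts on at most $\ell/3$ slots, so $O(1/\beta)$ exchanges bring all of them into one leg. Hence the number of moves is constant. After the last gate, the verifier reads off the all-zero entry from its list.

The total time is $2^{\ell+O(\delta n)}+2^{2n/3+O(\beta n)}$. Choose $\beta$ small enough that $\ell\ge n/2$, $D\le2^n$, and the second term is at most $2^{(1-\beta)n}$. ∎

### 5.2 Three Constructions

Consider a $2^{3t}\times2^{3t}$ matrix. Write its row index as $(i_1,i_2)$ and its column index as $(j_1,j_2)$, where $i_1,j_1$ have $2t$ bits and $i_2,j_2$ have $t$ bits. The *operator split* has legs $i_1$, $j_1$, and $(i_2,j_2)$.

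Each operator $E_i$ or $E_i^{\mathsf T}$ from Section 3.3 consists of four $0/1$ gates, one per block. Each of these gates reads and writes at most $s/4+o(s)$ bits.

**Lemma 7.** *The following can be done within a narrow program.*

1. *A brick on at most $n$ bits can be produced with $7$ gates.*
2. *If $X$ is a brick for the operator split and $6t\le(1-\gamma/2)n$, then a $2^{3t}\times2^{3t}$ matrix $S$ can be replaced by $XS$ with $11$ gates.*
3. *If $\varphi$ is a projection on $\{0,1\}^n$, then a table $A$ on $n$ bits can be replaced by $z\mapsto A(\varphi(z))$ with $18$ gates.*

*The gates can be written down in time $2^{2n/3+o(n)}$.*

*Proof.* (1) Four gates, each writing a quarter of every leg, produce the indicator that the three legs hold the same value $a$. Three more gates replace these copies of $a$ by the vectors $u_a$, $v_a$, and $w_a$ of the brick.

(2) Write
$$X(i,j)=\sum_{a\in\{0,1\}^{2t}}u_a(i_1)\,v_a(j_1)\,w_a(i_2,j_2).$$
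We compute $XS$ in three steps:
$$\begin{aligned}
S_1(a,j_2,l)&=\sum_{j_1}v_a(j_1)\,S(j_1,j_2,l),\\
S_2(a,i_2,l)&=\sum_{j_2}w_a(i_2,j_2)\,S_1(a,j_2,l),\\
(XS)(i_1,i_2,l)&=\sum_au_a(i_1)\,S_2(a,i_2,l).
\end{aligned}$$
The first and third steps are single gates on $2t$ bits. The second involves $3t$ bits, which is too many. However, each of its summands is an entrywise product in the index $a$, so we may use (2) with $s=2t$.

Apply $E_2$ to the index $a$, replacing it by a pair $(g,g')$ of indices with $t+o(n)$ bits each. Then apply a gate that reads $(g,j_2)$ and writes $(g'',i_2)$. Its entry is the $(g'',g)$ entry of the matrix obtained by applying $E_1$ to the table $a\mapsto w_a(i_2,j_2)$. Finally, apply $E_3^{\mathsf T}$ to $(g'',g')$. By (2), the result is $S_2$.

In total we use $1+4+1+4+1$ gates. Each reads and writes at most $2t+o(n)\le n/3$ bits, and every register has at most $6t+o(n)\le n$ bits.

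(3) For every variable that occurs in $\varphi$, choose one output position containing it as its representative. Divide the remaining positions into ten batches of size at most $\lceil n/10\rceil$.

For each batch, one gate reads the batch and the relevant representatives. It writes the representatives back unchanged if the batch has the values prescribed by $\varphi$, and gives zero otherwise. Four further gates rename the representatives as variables of $z$, negating where necessary. Four all-ones gates create the variables that do not occur. ∎

## 6 Tensors of High Rank

**Theorem 1** (restated). *There is a constant $\Delta>0$ with the following property. For every finite field $\mathbb F$, there is a deterministic polynomial-time algorithm with an NP oracle that, given $1^N$, outputs a tensor $\mathcal A_N\in\mathbb F^{N\times N\times N}$ such that $\operatorname{rank}(\mathcal A_N)\ge N^{1+\Delta}$ for infinitely many $N$.*

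*Proof.* Let $p$ be the characteristic of $\mathbb F$, and take $\beta$ from Lemma 6. The constants $\gamma$ and $\delta$ are fixed in the analysis of the running time.

For input length $\nu$, put $n=3\nu$. By Theorem 2, there is a unary language
$$L\in\mathsf{NTIME}[2^{(1-\gamma/4)n}]\setminus\mathsf{NTIME}[2^{(1-\gamma/2)n}].$$
Apply Theorem 3 to $1^\nu$. For large $n$ we have $r\le n$, and we pad to $r=n$. The number of projections and the size of $\Psi$ are polynomial in $n$. We give a protocol for the claim $1^\nu\in L$, in which the prover starts with some $\pi$ satisfying (1).

*Parameters.* Let $m=3\lfloor(1-\gamma)n/3\rfloor$. Write $z\in\{0,1\}^n$ as $(j,y)$, where $y\in\{0,1\}^m$ and $j$ takes $B=2^{n-m}$ values. Let $q_j$ be the least power of the $j$-th prime that exceeds $p2^n$, and let $P=\prod_jq_j$. Let $\epsilon_j\in[0,P)$ be $1$ modulo $q_j$ and $0$ modulo every other $q_{j'}$.

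Let $M=p^e$ be the least power of $p$ above $P^{13}$. Then $B,e\le2^{O(\gamma n)}$. Apply Lemma 1 with $s=m$ and write $s'=3t$, so that $6t=m+o(n)$.

*Expressions.* An *expression* is a linear combination, with coefficients in $[0,M)$, of the outputs of $2^{O(\gamma n)}$ narrow programs with at most $50$ gates each. It *represents* every table congruent to it modulo $M$.

We can run a norm test on any expression on $m$ or $6t$ bits. Indeed, Lemma 6 supplies the inner products required by Lemma 4, since bricks are program outputs by Lemma 7(1). One test takes time
$$2^{m+O(\delta n)}+2^{(1-\beta)n+O(\gamma n)}. \tag{3}$$

*Committing to a table.* Suppose that the prover holds a table $H$ on $m$ bits with entries in $[0,P^3]$. It applies Lemma 2 to $E_1H$, with the operator split and modulus $M$. The verifier guesses the resulting combination $X$ of $2^{O(\gamma n)}$ bricks and runs two tests:

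- the zero test on $X-E_1E_1^{\mathsf T}X$;
- the norm test on $E_1^{\mathsf T}X$, with bound $2^mP^6$.

These expressions use at most $15$ gates per program, and the prover passes both tests.

Conversely, suppose that both tests pass for some guess $X$. The second test defines an integer table $H\equiv E_1^{\mathsf T}X\pmod M$. Together, the tests give
$$X\equiv E_1H\pmod M,\qquad |H(y)|\le2^{m/2}P^3\le P^4\ \text{ for all }y. \tag{4}$$
We say that $H$ is *committed*. It is represented by $E_1^{\mathsf T}X$, with $11$ gates per program.

For any table $S$ on $m$ bits, (2) and (4) give
$$H\circ S\equiv E_3^{\mathsf T}(X\cdot E_2S)\pmod M .$$
By Lemma 7(2), multiplying an expression by $H$ therefore adds $4+11+4=19$ gates to each program. It multiplies the number of programs by $2^{O(\gamma n)}$. Hence a product of up to three committed tables is represented by an expression with at most $49$ gates per program.

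*The protocol.* By Lemma 2 with one request, the prover finds a sum $A$ of at most $\lceil2^{\delta n/3}\rceil$ bricks with $A\equiv\pi\pmod p$. The verifier guesses $A$. Any such sum of bricks satisfies $0\le A<2^n$.

For $c\in[d]$, define
$$G_c(y)=\sum_j\epsilon_j\,A(\varphi_c(j,y)).$$
Then $0\le G_c\le BP2^n\le P^3$, and $G_c(y)\equiv A(\varphi_c(j,y))\pmod{q_j}$. The table $G_c$ is represented by an expression with $7+18+1$ gates per program: use parts (1) and (3) of Lemma 7, and then one gate to select $j$.

Put $\kappa_0=1$, and $\kappa_i=p2^{i-1}$ for $1\le i\le n$. The prover writes
$$A(x)=\sum_{i=0}^n\kappa_ih_i(x),\qquad h_i(x)\in\{0,1\},\quad h_0=\pi .$$
For all $c$ and $i$, it commits to the table $H_{c,i}$ with entries in $[0,P)$ defined by
$$H_{c,i}(y)\equiv h_i(\varphi_c(j,y))\pmod{q_j}\quad\text{for every }j.$$

Consider the following tables:
$$H_{c,i}\circ H_{c,i}-H_{c,i}\qquad\text{for all }c,i; \tag{5}$$
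$$G_c-\sum_i\kappa_iH_{c,i}\qquad\text{for all }c; \tag{6}$$
$$(H_{c_1,0}-b_1)\circ(H_{c_2,0}-b_2)\circ(H_{c_3,0}-b_3)\qquad\text{for all clauses of }\Psi. \tag{7}$$
In (7), the clause asserts that variable $c_s$ has value $b_s\in\{0,1\}$ for some $s\in\{1,2,3\}$. Shorter clauses are padded by repeating a literal.

For the prover's choices, each table $F$ in (5)–(7) is divisible by $P$ and satisfies $|F|\le P^3$. For each $F$, the prover commits to $Z_F=(F+P^3)/P$, and the verifier runs the zero test modulo $M$ on
$$F+P^3-PZ_F. \tag{8}$$
This table is represented by an expression, since the all-ones table needs only four gates. The verifier accepts if all tests pass. Completeness follows from the construction.

*Soundness.* Suppose that the verifier accepts. By (4), the entries of (8) have absolute value less than $P^{13}<M$. So (8) vanishes over the integers, and all the tables (5)–(7) are divisible by $P$.

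Define $\pi'(x)=1$ if $A(x)\equiv1\pmod p$, and $\pi'(x)=0$ otherwise. Fix $z=(j,y)$. Since $q_j$ is a prime power, (5) shows that $H_{c,i}(y)$ is congruent modulo $q_j$ to some $\eta_{c,i}\in\{0,1\}$. By (6),
$$A(\varphi_c(z))\equiv\sum_i\kappa_i\eta_{c,i}\pmod{q_j}.$$
Both sides lie in $[0,p2^n]$, so they are equal. Reducing modulo $p$ gives $\eta_{c,0}=\pi'(\varphi_c(z))$.

By (7), the number $\prod_s(\eta_{c_s,0}-b_s)\in\{-1,0,1\}$ is divisible by $q_j$, and hence is zero. So every clause is satisfied at $z$. Therefore $\pi'$ satisfies (1), and $1^\nu\in L$.

*Running time.* There are $\operatorname{poly}(n)$ tests, each of cost (3). Guessing $A$ and the commitments, and writing down all expressions, takes time $2^{2n/3+O(\gamma n)}$.

Choose $\gamma$ small enough that this cost and the second term of (3) are both at most $2^{(1-\gamma)n}$. The total time is then $2^{(1-\gamma)n+O(\delta n)}$. Choose $\delta$ small enough that this is at most $2^{(1-2\gamma/3)n}$. None of these choices depends on $p$.

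*The prover gets stuck.* Let the verifier reject the finitely many lengths that are too small for the estimates above. It accepts a subset of $L$ that lies in $\mathsf{NTIME}[2^{(1-\gamma/2)n}]$. By the choice of $L$, there are infinitely many $\nu$ for which $1^\nu\in L$ but the verifier has no accepting path.

By completeness, for each such $\nu$ the prover gets stuck, whichever $\pi$ it starts from and however its requests are answered. It is stuck at a tensor of some side $k\ge2^{\delta n}$ whose rank over $\mathbb F_p$ exceeds $k^{1+\delta}$.

*The construction.* On input $1^N$, proceed as follows.

1. For every $\nu\le(\log_2N)/\delta$, other than the finitely many small lengths, use the oracle to find a $\pi$ satisfying (1), if there is one.
2. Run the prover on each $\pi$ found. Use the oracle to answer its requests, or to learn that it is stuck.
3. Among the tensors of side at most $N$ at which a prover got stuck, output one of largest side, padded with zeros. If there is none, output the zero tensor.

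Each run takes time $2^{O(\nu)}=N^{O(1/\delta)}$. For each of the infinitely many $\nu$ above, take $N$ to be the side $k$ at which its run gets stuck. The algorithm examines this $\nu$, so it outputs a tensor of side exactly $N$ at which a prover got stuck. That tensor has rank above $N^{1+\delta}$ over $\mathbb F_p$. These values of $N$ are unbounded.

Finally, let $\mathbb F$ have degree $f$ over $\mathbb F_p$. Take a decomposition of the output over $\mathbb F$ with $R$ terms. Expand the first two vectors of each term in an $\mathbb F_p$-basis of $\mathbb F$, and apply entrywise an $\mathbb F_p$-linear map $\mathbb F\to\mathbb F_p$ that fixes $1$. This gives a decomposition over $\mathbb F_p$ with at most $f^2R$ terms. Hence $R>N^{1+\delta}/f^2$, and the theorem holds with $\Delta=\delta/2$. ∎

*Proof of Corollary 1.* Suppose that the cubic form is computed with $s$ multiplication gates. By [BS83], its derivatives in $z_1,\dots,z_N$ can be computed together with at most $3s$ nonscalar multiplications. These derivatives form the bilinear map of $\mathcal A_N$, so $\operatorname{rank}(\mathcal A_N)\le6s$ by [Str73]. ∎

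*Proof of Corollary 2.* Take $\nu$ with $1^\nu\in L$ for which every run of the prover gets stuck. Let $i$ be the largest number of requests answered in any run. Let $N$ be the side of the next request in one run attaining this maximum. The advice is $(\nu,i)$, which has $O(\log N)$ bits.

The machine guesses and checks $\pi$ and the answers to the first $i$ requests. If the next request has side $N$, it accepts and outputs that tensor. By the maximality of $i$, the tensor has rank above $N^{1+\delta}$ over $\mathbb F_p$. We pass to $\mathbb F$ as before. ∎
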